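# Compact complex manifolds realize every finite homotopy type in any range of degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$ there is an integer $n(k)$ such that every connected finite CW complex receives a $k$-connected map from a compact complex manifold of dimension $n(k)$. This extends Taubes's theorem from fundamental groups to homotopy types. The manifolds are quotients of highly connected complex domains by virtual products of hyperbolic groups, modified by wall-crossings of LVMB type.

## 1. Introduction

How complicated can the topology of a compact complex manifold be? The strongest previous answers known to me are the following.

* **Fundamental groups.** Taubes [Ta] proved that every finitely presented group is the fundamental group of a compact complex threefold. Panov and Petrunin [PP] gave a second proof. Neither construction prescribes higher homotopy groups.
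* **Higher homotopy groups.** Biswas, Mj and Pancholi [BMP, §4] raised the problem of how many homotopy groups of a compact complex manifold with given $\pi_1$ can vanish. They noted that Taubes's manifolds have $\pi_2\ne0$, and settled finite groups and some other special classes.
* **Homology.** Bosio and Meersseman [BM] proved that the LVM manifolds of [LV, Me] can have arbitrary torsion in homology. The rest of the homotopy type is not prescribed. These manifolds, and the more general LVMB manifolds [Bo], have free abelian fundamental group. Cupit-Foutou and Zaffran [CZ] described them as deformations of intermediate GIT quotients, and proposed enlarging the family by adding a discrete factor to the acting group.

Without compactness, every finite homotopy type occurs, even among Stein manifolds [El] and Oka manifolds [GKW]. We prove the compact counterpart. A map is *$k$-connected* if it induces isomorphisms on $\pi_i$ for $i<k$ and a surjection on $\pi_k$.

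**Theorem A.** *For every $k\ge2$ there is an integer $n(k)$ with the following property. For every connected CW complex $K$ with finite $k$-skeleton and every $n\ge n(k)$, there are a compact connected complex manifold $M$ of dimension $n$ and a $k$-connected map $M\to K$.*

Thus a complex structure on a closed manifold of large dimension imposes no condition on its homotopy type in low degrees. This covers homotopy groups, Postnikov invariants, cup products, Massey products and Steenrod operations simultaneously.

**Corollary B.**

1. *Every connected finite CW complex is a homotopy retract of a compact complex manifold with the same fundamental group.*
2. *A group is the fundamental group of a compact complex manifold with $\pi_2=\dots=\pi_{k-1}=0$ if and only if it is of type $F_k$.*
3. *Any finitely generated abelian groups $A_2,\dots,A_{k-1}$ occur as the groups $H_2,\dots,H_{k-1}$ of a simply connected compact complex manifold of dimension $n(k)$. The same holds for $\pi_2,\dots,\pi_{k-1}$.*

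*Proof.* For (1), take $k\ge\dim K$, so that $M\to K$ has a homotopy section. For (2), apply Theorem A to a classifying space. Conversely, attaching cells of dimension $>k$ to such a manifold gives a classifying space with finite $k$-skeleton. For (3), use a wedge of Moore spaces or a product of Eilenberg–Mac Lane spaces. ∎

Part (2) solves the problem of [BMP] for all groups. I do not estimate $n(k)$, which must tend to infinity with $k$. Theorem A does not prescribe the tangent bundle or the diffeomorphism type of $M$.

### Outline and sources

In §§2–5 we show that, in the given range, $K$ is obtained from a classifying space $B\Lambda$ by attaching only 2-cells, where $\Lambda$ has finite index in a product of cubulated hyperbolic groups. Replacing cells by acyclic groups is the idea of Kan and Thurston [KT]. Leary's CAT(0) version [Le] does not supply the hyperbolicity we need. We obtain it by adapting Osajda's thickening construction [Os]; compare also [JS].

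In §6 we approximate $B\Lambda$ by a compact complex manifold. We use Anosov representations [DFWZ] and their domains in flag manifolds [GW, KLP], whose complex quotients were studied in [DS]. The topology of the flag manifold is removed by an intermediate quotient as in [CZ, §2] and [Sa], spread over a Grassmannian.

In §7 we attach 2-cells holomorphically, by a local version of the wall-crossing of [BM].

### Conventions

A map is *$k$-acyclic* if the relative integral homology of its mapping cylinder vanishes in degrees $\le k+1$. A space or group is $k$-acyclic if its map to a point is, that is, if its reduced homology vanishes in degrees $\le k$. Both $k$-acyclic maps and $k$-connected maps are closed under composition and homotopy colimits.

We write $Y_{hA}$ for the Borel construction, and identify a poset with its order complex. We use three standard facts about a group $A$ acting on a poset $\mathcal P$.

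* **(F1)** Let $\pi:\mathcal P\to\mathcal P'$ be an invariant order-preserving map. If every $\pi^{-1}(\mathcal P'_{\ge p})_{hA}$ is $k$-acyclic, then $\mathcal P_{hA}\to\mathcal P'$ is $k$-acyclic. This is the homological form of Quillen's fibre lemma.
* **(F2)** Let $A'\lhd A$. If $\mathrm{Stab}_A(\sigma)\to \mathrm{Stab}_{A/A'}(A'\sigma)$ is $k$-acyclic for each simplex $\sigma$, then $\mathcal P_{hA}\to(|\mathcal P|/A')_{h(A/A')}$ is $k$-acyclic. This follows by induction on skeleta.
* **(F3)** If $|\mathcal P|/A$ is connected, then $\pi_1(|\mathcal P|/A)$ is the quotient of $\pi_1(\mathcal P_{hA})$ by the normal closure of the vertex stabilizers.

A simplicial complex is *flag-no-square* if it is flag and has no induced 4-cycle. A group is *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex.

## 2. A module with a fixed vector and no low-degree homology

Call a nontrivial group *basic* if it has a finite $C'(1/6)$ presentation with acyclic presentation complex. No relator is then a proper power, so the complex is aspherical. Thus basic groups are acyclic, torsion-free and non-elementary hyperbolic. They are cubulated by [Wi].

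Fix $k\ge1$ and a prime $p>2k+1$.

**Lemma 2.1.** *There are a finite product $D$ of basic groups, a finite $\mathbb F_p[D]$-module $V$, and a $D$-fixed vector $z\ne0$ in $V$, such that*
$$H_i(D;V^{\otimes j})=0\qquad(0\le i\le k,\quad 1\le j\le 2k).$$

*Proof.* Put $b=2k+1$ and let $V_0$ have basis $e_0,\dots,e_b$. Let $R_0\cong\mathbb F_p^b\rtimes SL_b(\mathbb F_p)$ be the stabilizer of $e_0$ in $SL(V_0)$. It is perfect.

We claim that $V_0^{\otimes j}$ has zero $R_0$-coinvariants for $1\le j\le2k$. A basis tensor involving some $e_a$ with $a\ge1$ omits some $e_c$ with $c\ge1$. Scale $e_a$ by a generator of $\mathbb F_p^*$ and $e_c$ by its inverse. This multiplies the tensor by a scalar other than $1$. The remaining basis tensor $e_0^{\otimes j}$ equals $(g-1)(e_1\otimes e_0^{\otimes(j-1)})$, where $g$ is the transvection $e_1\mapsto e_1+e_0$. This proves the claim.

Next, $R_0$ is a quotient of a basic group $D_0$. Choose generators $x_1,\dots,x_n$ of $R_0$, with $n\geq 2$, and products of commutators $c_i$ in these letters with $x_i=c_i$ in $R_0$. Put $u=x_1^{|R_0|}$ and $v=x_2^{|R_0|}$, and take the relators
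$$x_i^{-1}c_i\prod_{j=iM+1}^{(i+1)M}[u^j,v^j]\qquad(1\le i\le n).$$
A subword containing four complete syllables of one of these products determines its position. So pieces have length $O(M)$, while relators have length at least $M^2$. For large $M$ the presentation is $C'(1/6)$. Its exponent-sum matrix is $-I$, so its complex is acyclic.

Take $D=D_0^{k+1}$, $V=V_0^{\boxtimes(k+1)}$ and $z=e_0^{\otimes(k+1)}$. Each of the $k+1$ factors in the Künneth formula has $H_0=0$, which gives the vanishing. ∎

Let $V(i)$ denote $V$ as a module over $D^m$ through the $i$-th projection.

**Lemma 2.2.** *Let $D^m$ act on a finite group $P$ with an invariant central subgroup $Z$. Suppose that $P/Z$ is a direct sum of modules $V(i)$, and that $Z$ is a direct sum of modules $V(i)\otimes V(j)$. Then $P\rtimes D^m$ is $k$-acyclic.*

*Proof.* The homology is finitely generated in each degree, so it suffices to use prime fields as coefficients. Only $\mathbb F_p$ needs an argument.

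For a finite $\mathbb F_p$-vector space $A$, the group $H_n(A;\mathbb F_p)$ is naturally the sum, over $i+2j=n$, of $\Lambda^iA$ tensored with the $j$-th divided power of $A$. For $n<p$ these are natural direct summands of tensor powers of $A$.

Hence, for $1\le a+b\le k$, the module $H_a(P/Z;\mathbb F_p)\otimes H_b(Z;\mathbb F_p)$ is a direct summand of a sum of tensor products of between $1$ and $2k$ modules $V(i)$. By Lemma 2.1 and the Künneth formula, its $D^m$-homology vanishes in degrees $\le k$.

Now apply the Hochschild–Serre spectral sequence to $Z\lhd P\rtimes D^m$. Compute its $E^2$-term by the same spectral sequence for $P/Z\lhd(P/Z)\rtimes D^m$. In total degrees $\le k$, only $H_0(D^m;\mathbb F_p)$ remains. ∎

## 3. Prisms over a cube complex

**Definition.** A *$k$-model* of a finite simplicial complex $K$ is a triple $(G,L,f)$ as follows.

* $G=G_{\rm fin}\rtimes D_G$ is a $k$-acyclic group, where $G_{\rm fin}$ is finite solvable and $D_G$ is a finite, possibly empty, product of basic groups.
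* $L$ is a finite flag-no-square complex with a simplicial $G$-action.
* $f:L\to K$ is a $G$-invariant simplicial map, and $f^{-1}(\sigma)_{hG}$ is $k$-acyclic for every nonempty closed simplex $\sigma$.
* Every vertex of $K$ is the image of a vertex fixed by $D_G$.

By Mayer–Vietoris, $f^{-1}(K')_{hG}\to K'$ is then $k$-acyclic for every subcomplex $K'$. Also $D_G$ normally generates $G$, because the quotient by its normal closure is perfect and solvable.

The construction of this section will be used twice: to produce models by induction on dimension, and then to produce $\Lambda$.

### 3.1. The data

A finite cube complex $Q$ is *$m$-folded* if it has a map to $[0,1]^m$ that sends each cube isomorphically to a face and is injective on the union of the cubes containing any given vertex. Each cube $C$ then has a set of directions $J(C)\subset[m]=\{1,\dots,m\}$. Put
$$N_C=\{I\subset[m]: I\subset J(C')\text{ for some cube }C'\supset C\}.$$
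For $I\in N_C$ there is a unique cube containing $C$ with directions $I\cup J(C)$.

For example, the cubical subdivision $K^\square$ of a simplicial complex $K$ has a cube $[\sigma,\tau]$ for each pair $\emptyset\ne\sigma\subset\tau\in K$. Suppose the vertices of $K$ are coloured by $[m]$, injectively on each closed vertex star. Sending $\sigma$ to the indicator vector of its colours makes $K^\square$ $m$-folded.

Fix the following:

* an $m$-folded complex $Q$;
* a simplicial complex $N$ with vertex set $[m]$ that contains every $J(C)$;
* a $(k+m)$-model $(G,L,f)$ of the barycentric subdivision $\operatorname{sd}N$.

Let $S$ be the vertex set of $L$. A vertex $y\in S$ has a *label* $f(y)$, which is a nonempty simplex of $N$, and a *colour* $c(y)=\max f(y)$. Let $L_C$ be the full subcomplex on the vertices with labels in $N_C$. We allow the empty simplex in $L_C$.

**Lemma 3.1.** *Let $I\in N_C$.*

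1. *If $I\ne\emptyset$, the full subcomplex $L_C[I]\subset L_C$ on the vertices with colours in $I$ has $(k+m)$-acyclic Borel construction.*
2. *The poset $\{T\in L_C:c(T)\supset I\}$ has $k$-acyclic Borel construction.*

*Proof.* (1) The complex $L_C[I]$ is the preimage under $f$ of the poset $\{\emptyset\ne\sigma\in N_C:\max\sigma\in I\}$. The relations $\sigma\supset\sigma\cap I\subset I$ contract this poset.

(2) If $I=\emptyset$, the poset is a cone and its Borel construction is $BG$. Otherwise $T\mapsto T\cap c^{-1}(I)$ retracts it equivariantly onto $\{T:c(T)=I\}$. This is the face poset of the fibre of $c:L_C[I]\to\Delta^I$ over the barycentre.

The cellular chain complex of that fibre is the relative chain complex of $(L_C[I],c^{-1}\partial\Delta^I)$, shifted down by $|I|-1$. By (1) and Mayer–Vietoris, the equivariant homology of this pair agrees with $H_*(\Delta^I,\partial\Delta^I)$ in degrees $\le k+m$. This proves (2). ∎

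### 3.2. Cosets and prisms

Take $D,V,z$ from Lemma 2.1. Map $V\to[0,1]$ by $0\mapsto0$, $z\mapsto1$, and every other vector to $1/2$. Put
$$X=Q\times_{[0,1]^m}V^m .$$
A point $x\in X$ has coordinates $x_i\in V$ and lies over the centre of a cube $C(x)$. The directions of this cube are $J(x)=\{i:x_i\ne0,z\}$. Write $N_x=N_{C(x)}$ and $L_x=L_{C(x)}$.

The group $D^m$ acts on $X$. The points with $J(x)=\emptyset$ form the vertex set $Q^0$, and they are fixed by $D^m$. Define $r:X\to Q^0$ by replacing $x_i$ with $0$ for all $i\in J(x)$.

For $I\in N_x$ and $v\in V^I\subset V^m$, define $x+v\in X$ by adding coordinates over the cube containing $C(x)$ with directions $I\cup J(x)$. Let $\mathcal C$ be the poset of all *cosets* $x+V^I\subset X$, ordered by inclusion.

The cosets with $J(x)\subset I$ are fixed by $D^m$. They form a copy of the poset $\mathcal Q$ of cubes of $Q$. The map
$$\kappa:\mathcal C\to\mathcal Q,\qquad x+V^I\mapsto x+V^{I\cup J(x)}$$
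is an invariant order-preserving retraction, with $\kappa\ge\mathrm{id}$.

We have
$$T\in L_x\ \Longrightarrow\ c(T)\in N_x\ \text{ and }\ T\in L_{x+v}\text{ for all }v\in V^{c(T)}.\tag{1}$$
Indeed, the labels of a nonempty $T$ form a chain whose largest member $\tau\in N_x$ contains $c(T)$. The cube containing $C(x)$ with directions $\tau\cup J(x)$ also contains $C(x+v)$. So $\tau\in N_{x+v}$.

Let $W$ be the graph product of copies $V_y$ of $V$, for $y\in S$: thus $V_y$ and $V_{y'}$ commute when $y,y'$ are adjacent in $L$. The group
$$E=G\times D^m$$
acts on $W$. Here $G$ permutes the factors, and $D^m$ acts on $V_y$ through its $c(y)$-th projection.

Let $P$ be one of the following groups:

* the two-step nilpotent quotient $W/[W,[W,W]]$;
* a free product $W*F$, where $F$ is a free group with trivial $E$-action.

In both cases there is a natural homomorphism $P\to V^S$. For $T\in L$, the product $V^T=\prod_{y\in T}V_y$ embeds in $P$. Let $\varphi:V^T\to V^{c(T)}$ add the coordinates of each colour.

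A *prism* is a subset of $X\times P$ of the form
$$[x,w,T]=\{(x+\varphi(v),wv):v\in V^T\},\qquad T\in L_x .$$
By (1), any of its points can serve as the base point $(x,w)$. The prisms containing it are the $[x,w,T']$ with $T\subset T'\in L_x$. Let $\mathcal R$ be the poset of prisms.

The group $\widehat G=P\rtimes E$ acts on $X\times P$ and on $\mathcal R$. Here $P$ acts by left multiplication on the second factor, and $E$ acts on both factors, with $G$ acting trivially on $X$. Projection to $X$ gives an equivariant map $\mathcal R\to\mathcal C$.

**Proposition 3.2.** *Let $\mathcal U\subset\mathcal C$ be upward closed and $D^m$-invariant, with preimage $\mathcal R(\mathcal U)\subset\mathcal R$. Then $\kappa$ induces a $k$-acyclic map*
$$\mathcal R(\mathcal U)_{h\widehat G}\longrightarrow\mathcal U\cap\mathcal Q .$$

*Proof.* The quotient of $|\mathcal R(\mathcal U)|$ by $P$ is the order complex of
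$$\mathcal S=\{(T,x+V^{c(T)}):T\in L_x,\ x+V^{c(T)}\in\mathcal U\}.$$
We show that each of the following maps is $k$-acyclic:
$$\mathcal R(\mathcal U)_{h\widehat G}\to\mathcal S_{hE}\to\mathcal U_{hD^m}\to\mathcal U\cap\mathcal Q .$$

*First map.* Consider a chain of prisms with simplices $T=T_0\subset\dots\subset T_n$, and put $I=c(T)$. After translating by $P$, its smallest member is $[x,1,T]$ with $x_i\in\{0,z\}$ for $i\in I$.

An element $w\cdot(g,d)$ sends this prism to $[dx,w,gT]$. It therefore fixes the prism exactly when $gT=T$, $w\in V^T$ and $dx=x+\varphi(w)$. Since $d$ fixes $x_i$ for $i\in I$, the last condition says that $\varphi(w)=0$ and $dx=x$. So the stabilizer of the chain is
$$(K_T\rtimes D^I)\rtimes H,\tag{2}$$
where
$$K_T=\ker(\varphi|_{V^T}),\qquad H=\bigcap_j\mathrm{Stab}_G(T_j)\times\prod_{i\notin I}\mathrm{Stab}_D(x_i).$$
The corresponding stabilizer in $E$ is $D^I\times H$. The module $K_T$ is a direct sum of modules $V(i)$ with $i\in I$. By Lemma 2.2 and the acyclicity of $D^I$, the map $K_T\rtimes D^I\to D^I$ is $k$-acyclic. It stays so after taking the Borel construction by $H$. Apply (F2).

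*Second map.* The preimage in $\mathcal S$ of the set of cosets containing $x+V^I$ is $\{T\in L_x:c(T)\supset I\}$. By Lemma 3.1 and (F1), the map $\mathcal S_{hG}\to\mathcal U$ is $k$-acyclic. Take the Borel construction by $D^m$.

*Third map.* The map $\kappa$ is an equivariant deformation retraction of $\mathcal U$ onto $\mathcal U\cap\mathcal Q$, on which $D^m$ acts trivially. So $\mathcal U_{hD^m}\simeq(\mathcal U\cap\mathcal Q)\times BD^m$, and $D^m$ is acyclic. ∎

For $A\subset Q^0$, let $\mathcal U_A$ be the set of cosets meeting $r^{-1}(A)$, and put $\mathcal R_A=\mathcal R(\mathcal U_A)$. Then $\mathcal Q_A:=\mathcal U_A\cap\mathcal Q$ is the poset of cubes with a vertex in $A$.

**Lemma 3.3.** *For $q\in Q^0$, the group $\pi_1((\mathcal R_q)_{h\widehat G})$ is normally generated by the stabilizer $E$ of the one-point prism $(q,1)$.*

*Proof.* We first show that the orbit space is simply connected. It is a union of cones $|\{T\in L_x\}|/G$, one for each $D^m$-orbit of points $x\in r^{-1}(q)$. Add these cones in order of increasing $|J(x)|$, starting with $x=q$.

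If $c(T)$ meets $J(x)$, the coset $x+V^{c(T)}$ contains a point of $r^{-1}(q)$ with smaller $J$. Otherwise all its other points in $r^{-1}(q)$ have larger $J$. So the cone of $x\ne q$ meets the earlier cones in
$$|\{T\in L_x:c(T)\cap J(x)\ne\emptyset\}|/G .$$
This is homotopy equivalent to $L_x[J(x)]/G$, which is nonempty and connected by Lemma 3.1. By van Kampen's theorem the orbit space is simply connected.

By (F3), it remains to show that killing $E$ kills all vertex stabilizers. We use that a subgroup fixing an edge has conjugate images in $\pi_1$ at the two ends of the edge.

In (2) we may take $x\in r^{-1}(q)$. The subgroup $D^I\times H$ fixes $(x,1)$. Also $K_T$ lies in the normal closure of $D^I$, because $K_T$ is abelian and $K_T\rtimes D^I$ is perfect. So it suffices to kill the stabilizer $G\times\mathrm{Stab}_{D^m}(x)$ of $(x,1)$.

This group is normally generated by $E_x=D_G\times\mathrm{Stab}_{D^m}(x)$. If $x\neq q$, pick $i\in J(x)$ and a $D_G$-fixed vertex $y$ with label $\{i\}$. Then $E_x$ fixes the prism $[x,1,\{y\}]$. It also fixes the point $(x',w')$ of this prism with $x'_i=0$. Since $r(x')=q$ and $|J(x')|<|J(x)|$, induction on $|J(x)|$ finishes the proof. ∎

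## 4. Existence of models

**Proposition 4.1.** *Every finite simplicial complex $K$ has a $k$-model for every $k\ge1$.*

*Proof.* We induct on $d=\dim K$, for all $k$ at once. For $d=0$ take $L=K$ and $G=1$.

Let $d\ge1$, and let $[m]$ be the vertex set of $K$. Take $Q=K^\square$, and let $N$ be the $(d-1)$-skeleton of the simplex on $[m]$. By induction, $\operatorname{sd}N$ has a $(k+m)$-model $(G,L,f)$. Apply §3 with $P=W/[W,[W,W]]$.

Let $L'$ be the complex with vertex set $X\times P$ whose simplices are the subsets of prisms. Since $r(x)$ is a simplex of $K$, we can put $f'(x,w)=\max r(x)$. We claim that $(\widehat G,L',f')$ is a $k$-model of $K$.

*The group.* For distinct nonadjacent $y,y'$, killing the other factors maps $P$ onto the Heisenberg group generated by $V_y$ and $V_{y'}$. Its commutator subgroup is $V_y\otimes V_{y'}$. It follows that $P$ is a central extension of $V^S$ by the direct sum of these tensor products.

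By Lemma 2.2, $P\rtimes D^m$ is $k$-acyclic. So is $\widehat G$, since $\widehat G/(P\rtimes D^m)=G$. Moreover $\widehat G=(P\rtimes G_{\rm fin})\rtimes(D_G\times D^m)$ has the required form.

*$L'$ is flag.* Let $(x,w)$ and the points $(x+\varphi(v_j),wv_j)$ be pairwise adjacent, where $v_j$ has support $T_j\in L_x$. Suppose $y\in T_i$ and $y'\in T_j$ were distinct and nonadjacent. Then $y\notin T_j$ and $y'\notin T_i$. So the image of $v_i^{-1}v_j$ in $V^S$ would have both $y$ and $y'$ in its support, contradicting adjacency.

Thus $\bigcup T_j$ is a clique. It lies in $L_x$, because $L$ is flag and $L_x$ is full. All the points lie in $[x,w,\bigcup T_j]$.

*$L'$ has no induced square.* An induced square gives a relation $v_1v_2v_3v_4=1$ in $P$, with supports $T_1,\dots,T_4\in L$. If $T_1\cup T_2$ were a clique, the square would have a diagonal, as above. So there are distinct nonadjacent $y\in T_1$ and $y'\in T_2$.

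Map the relation to the Heisenberg group of $y,y'$. Each $v_j$ maps into $V_y$ or $V_{y'}$. The images $\alpha\in V_y$ of $v_1$ and $\beta\in V_{y'}$ of $v_2$ are nontrivial. Abelianizing shows that $(v_3,v_4)$ maps to $(\alpha^{-1},\beta^{-1})$ or to $(\beta^{-1},\alpha^{-1})$. The first is impossible, since $[\alpha,\beta]=\alpha\otimes\beta\ne0$. Hence $y\in T_4\cap T_1$ and $y'\in T_2\cap T_3$.

Shifting indices gives distinct nonadjacent $u\in T_1\cap T_2$ and $u'\in T_3\cap T_4$. The four vertices are distinct: for instance, $y=u$ would put both $y$ and $y'$ in $T_2$. So $y,u,y',u'$ is an induced square in $L$, a contradiction.

*The map.* A prism lying over the cube $[\sigma,\tau]$ is sent by $f'$ into $\tau$. So $f'$ is simplicial, and it is clearly invariant. The vertex $(\{i\},1)$ is fixed by $E$ and maps to $i$.

Fix a nonempty simplex $\eta\in K$ and put $A=\{\sigma\in Q^0:\max\sigma\in\eta\}$. Then $f'^{-1}(\eta)$ is the full subcomplex on $r^{-1}(A)\times P$. Send each of its nonempty simplices to the smallest prism containing it. This is an equivariant map of posets to $\mathcal R_A$. The preimage of the elements below a given prism is a nonempty closed simplex. By Quillen's fibre lemma, the map is a homotopy equivalence.

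By Proposition 3.2, it remains to show that $\mathcal Q_A$ is contractible. A cube $[\sigma,\tau]$ belongs to $\mathcal Q_A$ exactly when
$$\tau\cap\eta\ne\emptyset\quad\text{and}\quad\max\sigma\le\max(\tau\cap\eta).$$
Send it to $\tau$ in the poset $\{\tau\in K:\tau\cap\eta\ne\emptyset\}$, which is contracted by $\tau\supset\tau\cap\eta\subset\eta$. The preimage of the elements below $\tau$ deformation retracts, by $[\sigma,\tau']\mapsto[\sigma,\tau]$, onto a poset in which there is a largest allowed $\sigma$. So this preimage is contractible, and Quillen's lemma applies again. ∎

## 5. An aspherical space with 2-cells attached

Fix $k\ge2$ and $m$. Let $N$ be the full simplex on $[m]$, and choose a $(k+m)$-model of $\operatorname{sd}N$. This determines $W$ and $E=G\times D^m$, independently of $Q$. Write
$$E=G_{\rm fin}\rtimes D_E,\qquad D_E=D_G\times D^m=D_1\times\dots\times D_\ell ,$$
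with each $D_i$ basic.

Choose generators $g_1,\dots,g_\nu$ of $E$. Let $F$ be free on $s_1,\dots,s_\nu$, and put
$$\Pi=(W*F)\rtimes E,\qquad t_j=s_jg_j .$$
Choose a finite-index normal subgroup $D_*\lhd D_E$ acting trivially on $G_{\rm fin}$ and on $W$. It is normal in $\Pi$. Put
$$R=E/D_*,\qquad\Gamma_0=\Pi/D_*=(W*F)\rtimes R .$$
The group $R$ is finite, and $\Pi$ embeds with finite index in $\Gamma_0\times D_E$.

A graph product of finite groups over a flag-no-square complex is hyperbolic [Mei]. So $\Gamma_0$ is hyperbolic. It is virtually torsion-free, since the kernel of $W*F\to V^S$ is torsion-free.

The poset of cosets $wV^T$ in $W$, with $T\in L$ and with intervals as cubes, is a CAT(0) cube complex [Da, Mei]. Form the same poset of cosets in $W*F$, and add edges from each one-point coset $w$ to each $ws_j$. The result $\Delta$ is a tree of CAT(0) cube complexes, hence is CAT(0). The group $\Gamma_0$ acts on it properly and cocompactly. So $\Gamma_0$ is cubulated.

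**Proposition 5.1.** *For every connected $m$-folded $Q$ there are a subgroup $\Lambda\le\Pi$ and $\Pi$-conjugates $t_{q,j}\in\Lambda$ of $t_j$, for $q\in Q^0$ and $1\le j\le\nu$, with the following properties.*

1. *$\Lambda$ has finite index in $\Gamma\times D_E$, for a non-elementary quasiconvex subgroup $\Gamma\le\Gamma_0$.*
2. *The space obtained from $B\Lambda$ by attaching a 2-cell along each $t_{q,j}$ has a $k$-connected map to $Q$.*

*Proof.* Apply §3 with $P=W*F$, so that $\widehat G=\Pi$. Regard $\mathcal R$ as a cube complex, with intervals as cubes. Add an edge from $(q,w)$ to $(q,ws_j)$ for all $q\in Q^0$, $w\in P$ and $j$. Call the result $\Sigma$.

Since $E$ fixes $q$ and commutes with $F$,
$$\Sigma_{h\Pi}\simeq\mathcal R_{h\Pi}\ \cup\ \bigcup_{q\in Q^0}\Big(BE\times\bigvee_{j=1}^\nu S^1\Big).\tag{3}$$
The piece indexed by $q$ is attached along the classifying space of the stabilizer of $(q,1)$. By Proposition 3.2, the space (3) is connected. So $\Pi$ is transitive on the components of $\Sigma$. Let $\Lambda$ be the stabilizer of one component $\Sigma_0$.

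(1) Consider the equivariant cubical map $\Sigma\to\Delta$ given by $[x,w,T]\mapsto wV^T$. The link of $[x,w,T]$ is the join of $|T|$ copies of the discrete set $V$ with the link of $T$ in $L_x$. When $T=\emptyset$ and $x\in Q^0$, it has $2\nu$ additional isolated points.

Since $L_x$ is full in $L$, this link embeds as a full subcomplex of the corresponding link in $\Delta$. So the map is a local isometry, and it embeds $\Sigma_0$ as a convex subcomplex [BH, II.4.14]. In particular $\Sigma_0$ is contractible and $\Sigma_{h\Pi}\simeq B\Lambda$.

The group $D_*$ acts trivially on $\Sigma$. The quotient $\Gamma=\Lambda/D_*$ acts cocompactly on the convex subcomplex $\Sigma_0\subset\Delta$, so it is quasiconvex in $\Gamma_0$. It contains a conjugate of $F$, and $\nu\ge2$ because $E$ is perfect and nontrivial. Since $\Lambda$ surjects onto $\Gamma$ and contains $1\times D_*$, it has finite index in $\Gamma\times D_E$.

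(2) Let $t_{q,j}$ represent the loop $(g_j,s_j)$ in the piece of (3) indexed by $q$. Attaching the 2-cells turns this piece into a space $O_q$.

The relations $s_jg_j=1$ in $E\times F$ make all the $g_j$ central. Since $E$ is perfect, $O_q$ is simply connected; compare Kervaire's treatment of knot groups [Ke]. Projecting away $BE$ gives a $k$-acyclic map from $O_q$ to a wedge of discs. So $O_q$ is $k$-acyclic.

The space $B=B\Lambda\cup\bigcup e^2$ is covered by the subcomplexes
$$B_q=(\mathcal R_q)_{h\Pi}\cup_{BE}O_q .$$
They are $k$-acyclic by Proposition 3.2 and Mayer–Vietoris. They are simply connected by Lemma 3.3. Extend $\kappa$ to $B\to|\mathcal Q|=Q$ by collapsing each $O_q$ to $q$. This sends $B_q$ into the cone $\mathcal Q_q$.

For a set $A$ of at least two vertices, apply Proposition 3.2 to $\bigcap_{q\in A}\mathcal U_q$. If $A$ lies in no cube, then $\bigcap_A B_q$ and $\bigcap_A\mathcal Q_q$ are both empty. Otherwise $\bigcap_A\mathcal Q_q$ has a least element, and $\bigcap_AB_q$ is $k$-acyclic.

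Van Kampen's theorem now shows that $B\to Q$ is an isomorphism on $\pi_1$. Lift both covers to the universal covering spaces. By Mayer–Vietoris, the map of universal covers is $k$-acyclic. By the relative Hurewicz theorem, $B\to Q$ is $k$-connected. ∎

The next lemma is what makes the dimension in Theorem A independent of $K$.

**Lemma 5.2.** *Let $m=6^{4k+2}$. Every connected CW complex $K$ with finite $k$-skeleton receives a $k$-connected map from a connected $m$-folded cube complex.*

*Proof.* Replace the $k$-skeleton by a homotopy equivalent finite polyhedron of dimension $\le k$ in $\mathbb R^{2k+2}$. The boundary of a smooth regular neighbourhood is a closed manifold of dimension $d=2k+1$. By general position it has a $k$-connected map to $K$.

Give this manifold a Riemannian metric and choose a maximal $\varepsilon$-separated set. For small $\varepsilon$, the open $\varepsilon$-balls about its points form a cover by convex sets. By comparing volumes, each ball meets at most $6^d$ of the balls, itself included.

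The nerve $K_1$ is homotopy equivalent to the manifold. A greedy colouring with $6^{2d}$ colours is injective on each closed vertex star. Take $Q=K_1^\square$. ∎

## 6. Highly connected domains of discontinuity

A representation $\rho:\Gamma\to GL_n(\mathbb C)$ of a non-elementary hyperbolic group is called *Anosov* here if the ratio $\sigma_1/\sigma_2$ of the two largest singular values of $\rho(\gamma)$ grows at least exponentially in the word length of $\gamma$. This agrees with the usual notion of a projective Anosov representation [BPS]. We use the following results.

* **(A1)** Every cubulated hyperbolic group has an Anosov representation [DFWZ].
* **(A2)** The Anosov condition is open [GW]. It passes to quasiconvex subgroups and to the semisimplification [GGKW].
* **(A3)** There are continuous equivariant limit maps $\xi$ and $\xi^*$ from $\partial\Gamma$ to lines and to hyperplanes, with $\xi(x)\subset\xi^*(x')$ if and only if $x=x'$. For $\gamma$ of infinite order, $\rho(\gamma)$ has unique eigenvalues of largest and of smallest modulus. Both are simple, with eigenlines $\xi(\gamma^+)$ and $\xi(\gamma^-)$ [GW, GGKW].
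* **(A4)** The group $\Gamma$ acts properly discontinuously and cocompactly on the open set of full flags $F_\bullet$ for which there is no pair $(x,l)$ with
$$\xi(x)\subset F_l\subset\xi^*(x).\tag{4}$$

Statement (A4) is the main theorem of [KLP] on balanced thickenings. The thickening consists of the orderings of a basis in which the first basis vector precedes the last. It is an ideal for the Bruhat order because (4) is a closed condition. It is balanced because the longest element of the Weyl group exchanges it with its complement.

Call the ratio of the two extreme eigenvalues in (A3), largest over smallest, the *multiplier* of $\gamma$. Its modulus exceeds $1$.

**Proposition 6.1.** *Let $\Gamma_0$ be a virtually torsion-free non-elementary hyperbolic group with an Anosov representation $\rho_0$. Let $\gamma_1,\dots,\gamma_\nu$ have infinite order, diagonalizable images and multipliers $\mu_1,\dots,\mu_\nu$. Given $k$ and $a$, there is a compact complex manifold $Y$ with a holomorphic $\Gamma_0$-action such that the following hold.*

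1. *Every non-elementary quasiconvex $\Gamma\le\Gamma_0$ acts freely, properly discontinuously and cocompactly on a $k$-connected open set $\Omega_\Gamma\subset Y$, and $\Omega_\Gamma\supset\Omega_{\Gamma_0}$.*
2. *For each $j$ there are a local biholomorphism $\psi_j:\mathbb C^{\dim Y}\to Y$, an invertible diagonal matrix $B_j$, and a linear map $\iota_j:\mathbb C^a\to\mathbb C^{\dim Y}$, such that*
$$\psi_j\circ B_j=\gamma_j\circ\psi_j,\qquad B_j\iota_j=\mu_j\iota_j,\qquad\psi_j\iota_j(\mathbb C^a\setminus0)\subset\Omega_{\Gamma_0}.$$

*Proof.* **The representation.** Let $U$ be the direct sum of $\rho_0\otimes\rho_0^*$ and the regular representation of a finite quotient of $\Gamma_0$ with torsion-free kernel. Then $U$ is faithful on finite subgroups. The element $\gamma_j$ is diagonalizable on $U$, with extreme eigenvalues $\mu_j^{\pm1}$ and corresponding eigenvectors $v_j^\pm$.

Add a trivial summand $\mathbb C^r$ with basis $e_1,\dots,e_r$. Take $r\ge\max(a+2\nu,\ \dim U+k+3)$ such that $n=\dim U+r$ is even.

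The singular values on $U\oplus\mathbb C^r$ are the ratios of those of $\rho_0$, together with copies of $1$. So $\sigma_1/\sigma_2$ for $\gamma$ is the smaller of the corresponding ratios for $\rho_0(\gamma)$ and $\rho_0(\gamma^{-1})$. Thus $U\oplus\mathbb C^r$ is Anosov. Its limit maps satisfy $\xi(x)\subset U$ and $\xi^*(x)\supset\mathbb C^r$, as one checks on the dense set of attracting fixed points.

**An intermediate quotient.** Let $b_j$ be an ordered eigenbasis for $\gamma_j$ of the form
$$v_j^-,\ e_1,\dots,e_{a+j},\ v_j^+,\ e_{a+j+1},\dots,e_r,\ \text{(remaining eigenvectors in }U).$$
Let $\delta_j\in(\mathbb C^*)^n$ be the diagonal matrix of $\gamma_j$ in this basis. Choose a logarithm $A_j\in\mathbb C^n$ of $\delta_j$. On the positions occupied by the $e_i$, take it to be $0$, except for the value $2\pi i$ in position $a+\nu+j+2$.

The positions $a+\nu+j+2$ and $a+j+2$ show that the $2\nu$ vectors $\operatorname{Re}A_j,\operatorname{Im}A_j$ are linearly independent. Choose further vectors $A_{\nu+1},\dots,A_{n/2}$ so that all the real and imaginary parts form a basis of $\mathbb R^n$. Let $\mathfrak h$ be the complex span of $A_1,\dots,A_{n/2}$.

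Then $\operatorname{Re}:\mathfrak h\to\mathbb R^n$ is an isomorphism. So $\exp\mathfrak h\cong\mathbb C^{n/2}$ is closed, it contains every $\delta_j$, and $(\mathbb C^*)^n=(S^1)^n\times\exp\mathfrak h$. This is a subgroup of the kind used in [CZ, Lemma 2.2].

Let $H\subset GL_n(\mathbb C)$ be the product of $\exp\mathfrak h$ and the upper unitriangular group. It is a closed, contractible, torsion-free complex subgroup. By the Iwasawa decomposition, $GL_n(\mathbb C)/H$ is diffeomorphic to the unitary group. It is a compact torus bundle over the flag manifold.

Let $\mathcal T$ be the tautological bundle on $\mathrm{Gr}(r,\mathbb C^{2r})$, and let $\mathrm{Fr}$ be the holomorphic frame bundle of $U\oplus\mathcal T$. Put
$$Y=\mathrm{Fr}/H .$$
This is a compact complex manifold, and $\Gamma_0$ acts on it through $U$, trivially on the Grassmannian.

We have $\mathrm{Fr}=(GL_n\times\mathrm{St})/GL_r$, where $\mathrm{St}$ is the space of linear injections $\mathbb C^r\to\mathbb C^{2r}$. So $\mathrm{Fr}$ fibres over $GL_r\backslash GL_n$ with fibre $\mathrm{St}$. Both are homotopy equivalent to $2r$-connected Stiefel manifolds. Hence $Y\simeq\mathrm{Fr}$ is $2r$-connected.

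**Proof of (1).** A point of $Y$ determines a full flag in a fibre of $U\oplus\mathcal T$. Let $\Omega_\Gamma$ be the set where this flag satisfies (4) for no $x\in\partial\Gamma$ and no $l$. This is well defined because (4) is $GL_r$-invariant. Clearly $\Omega_\Gamma\supset\Omega_{\Gamma_0}$.

Over a chart of the Grassmannian, $\Omega_\Gamma$ is equivariantly the product of the chart with a compact torus bundle over the domain of (A4). So the action is properly discontinuous and cocompact. A point stabilizer is finite, acts faithfully on $U$, and is conjugate into the torsion-free group $H$. Hence it is trivial.

For a fixed line contained in a fixed hyperplane, the flags with $F_l$ between them have complex codimension
$$l(n-l)-(l-1)(n-l-1)=n-1 .$$
Let the line vary in $U$, and let the hyperplane vary among those containing $\mathbb C^r$. These pairs form a projective variety of dimension less than $2\dim U$. So $Y\setminus\Omega_\Gamma$ lies in a closed analytic subset of codimension at least $n-1-2\dim U\ge k+2$. By general position, the inclusion $\Omega_\Gamma\subset Y$ is $(k+1)$-connected. Hence $\Omega_\Gamma$ is $k$-connected.

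**Proof of (2).** Trivialize $\mathcal T$ over an affine chart of the Grassmannian, with coordinate $\zeta$. Let $u$ range over strictly lower triangular matrices. Let $\theta$ range over a complex complement of $\mathfrak h$ in the diagonal matrices. Define
$$\psi_j(u,\theta,\zeta)=\big(\zeta,\ b_j(1+u)e^\theta H\big).$$
This is a local biholomorphism. Since $\delta_j\in H$,
$$\gamma_j\,\psi_j(u,\theta,\zeta)=\psi_j(\delta_ju\delta_j^{-1},\theta,\zeta).$$
This defines the diagonal matrix $B_j$.

Put $\iota_j(y)=(u(y),0,0)$, where $b_j(1+u(y))$ is the basis
$$v_j^-+\sum_{i=1}^ay_ie_i,\quad e_1+y_1v_j^+,\ \dots,\ e_a+y_av_j^+,\quad e_{a+1},\dots,e_{a+j},\ v_j^+,\ \dots$$
Only the first $a+1$ vectors have been changed. Conjugation by $\delta_j$ multiplies $u(y)$ by $\mu_j$. So $B_j\iota_j=\mu_j\iota_j$.

Suppose that the flag of this basis satisfies (4). The hyperplane $\xi^*(x)$ contains the first vector and all the $e_i$, so it contains $v_j^-$. By (A3), $x=\gamma_j^-$. Thus $\xi(x)=\mathbb Cv_j^-$ and $v_j^+\notin\xi^*(x)$.

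It follows that $l\le a+j+1$ and that $y_i=0$ for $i<l$. So $F_l$ is spanned by $v_j^-+\sum y_ie_i$ and $e_1,\dots,e_{l-1}$. Since $v_j^-\in F_l$, the remaining $y_i$ vanish too. Hence $y=0$. ∎

## 7. Attaching a 2-cell holomorphically

Let $|\lambda|>1$ and let $B\in GL_b(\mathbb C)$ be diagonal. Put
$$\mathcal N=\big((\mathbb C^a\setminus0)\times\mathbb C^b\big)\big/\langle(\lambda,B)\rangle .$$
This is a vector bundle over a Hopf manifold. A *Hopf tube* in a complex manifold is a holomorphic open embedding of a neighbourhood of the zero section of some such $\mathcal N$. The image of the zero section is its *core*. For $a\geq 2$ the core has fundamental group $\mathbb Z$.

**Proposition 7.1.** *Let $M$ be a compact complex manifold with a $k$-connected map $M\to B\Lambda$. Suppose $M$ has finitely many Hopf tubes with disjoint cores and with $a,b\ge k+1$. Let $t_1,t_2,\dots\in\Lambda$ be the images of generators of the fundamental groups of the cores. Then there are a compact complex manifold $M'$ of the same dimension and a $k$-connected map*
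$$M'\to B\Lambda\cup_{t_1}e^2\cup_{t_2}e^2\cup\cdots .$$

*Proof.* Consider one tube. Write $\lambda=e^\alpha$ and $B=\mathrm{diag}(e^{\beta_l})$. Put
$$\omega=2\pi\operatorname{Re}(1/\alpha)>0,\qquad\omega_l=\operatorname{Re}(i\beta_l/\alpha).$$
Subtracting $2\pi i$ from $\beta_l$ adds $\omega$ to $\omega_l$. So we may assume that all $\omega_l>0$.

Let $\mathbb C$ act on $(\mathbb C^a\setminus0)\times\mathbb C^b\times\mathbb C$ by
$$s\cdot(y,x,w)=\big(e^{\alpha s}y,\ (e^{\beta_ls}x_l)_l,\ e^{2\pi is}w\big).$$
A unique element of $\mathbb R\cdot\alpha^{-1}$ moves any given point into $\{|y|=1\}$. The complementary real flow $s=i\tau/\alpha$ preserves $|y|$. It multiplies $|x_l|$ by $e^{\omega_l\tau}$ and $|w|$ by $e^{-\omega\tau}$.

Therefore $\{|y|=|w|=1\}$ is a global cross-section for the action on $\{w\ne0\}$. Likewise $\{|y|=|x|=1\}$ is a global cross-section on $\{x\ne0\}$. Both actions are free and proper, and the quotients are complex manifolds:
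$$\{w\ne0\}/\mathbb C\cong S^{2a-1}\times\mathbb C^b\times S^1,\qquad\mathcal N':=\{x\ne0\}/\mathbb C\cong S^{2a-1}\times S^{2b-1}\times\mathbb C .$$
Setting $w=1$ identifies the first quotient biholomorphically with $\mathcal N$.

Define $\varrho(x)>0$ by $\sum_l|x_l|^2\varrho^{-2\omega_l}=1$ for $x\neq0$, and put $\varrho(0)=0$. The real flow multiplies $\varrho$ by $e^\tau$. So $h=\varrho(x)^\omega|w|$, defined on $\{|y|=1\}$, extends to a continuous $\mathbb C$-invariant function.

In the product coordinates above, $h=\varrho(x)^\omega$ on $\mathcal N$ and $h=|w|$ on $\mathcal N'$. Thus $h$ is proper on both. On both, the set $\{h>0\}$ is the same complex manifold $\{x\ne0,\ w\ne0\}/\mathbb C$.

For small $\varepsilon$ we can therefore replace the neighbourhood $\{h\le\varepsilon\}\subset\mathcal N$ of the core by $\{h\le\varepsilon\}\subset\mathcal N'$, gluing holomorphically along a collar. Doing this in all the tubes gives a compact complex manifold $M'$.

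Let $M^\circ$ be the complement in $M$ of the sets $\{h<\varepsilon\}$. The inclusion $M^\circ\subset M$ is $k$-connected by general position. Write $\mathbb S=S^{2a-1}\times S^{2b-1}$, and consider
$$\begin{array}{ccccc}
M^\circ&\longleftarrow&\coprod\mathbb S\times S^1&\longrightarrow&\coprod\mathbb S\times \mathbb D^2\\
\downarrow&&\downarrow&&\downarrow\\
B\Lambda&\longleftarrow&\coprod S^1&\longrightarrow&\coprod \mathbb D^2 .
\end{array}$$
The lower left map is given by the $t_i^{\pm1}$. The left square commutes up to homotopy, because $\mathbb S$ is simply connected and $B\Lambda$ is aspherical. All vertical maps are $k$-connected. So the induced map of homotopy pushouts is $k$-connected, and it is the required map. ∎

## 8. Proof of Theorem A

Fix $k\ge2$. Put $m=6^{4k+2}$ and $a=k+2$. Take $W$ and $E=G_{\rm fin}\rtimes(D_1\times\dots\times D_\ell)$ as in §5. Steps 1 and 2 do not involve $K$.

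**Step 1: generators and representations.** By (A1) and (A2), each $D_i$ has a semisimple Anosov representation $\rho_i$. The Zariski closure of its image is reductive, so a maximal compact subgroup is Zariski dense in it. The diagonalizable elements of the closure thus form a dense constructible set, which contains a dense open set $O$.

For $g\in D_i$, the open set $O\cap\rho_i(g)O^{-1}$ meets $\rho_i(D_i)$. Hence $g$ is a product of two elements with diagonalizable images. So $D_i$ has a finite generating set of nontrivial elements with diagonalizable images.

Let $g_1,\dots,g_\nu$ consist of these generators, for all $i$, together with generators of $G_{\rm fin}$. Define $\Pi$, $t_j$ and $\Gamma_0$ as in §5. Let $\bar t_j=s_j\bar g_j$ be the image of $t_j$ in $\Gamma_0$. The image of $t_j$ in $D_E$ is $g_j$ if $g_j$ lies in some $D_i$, and is trivial otherwise.

Choose an Anosov representation $\rho_0$ of $\Gamma_0$ by (A1). We have
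$$\Gamma_0=(W\rtimes R)*_R(R\times F).$$
So we may perturb the $\rho_0(s_j)$ independently within the centralizer of the finite group $\rho_0(R)$. Small perturbations remain Anosov. The centralizer is a product of general linear groups, so we can make each $\rho_0(s_j)$ diagonalizable. Then $\rho_0(\bar t_j)$ is diagonalizable too, since $\bar g_j$ has finite order and commutes with $s_j$.

The eigenspaces of $\rho_0(s_j)$ are $R$-invariant. So we may also multiply its top eigenvalue by any number close to $1$. This multiplies the multiplier of $\bar t_j$ by the same number.

For any $\mu$ with $|\mu|>1$, the numbers $\lambda^e$ with $\lambda^{e'}=\mu$ and integers $e,e'\ge1$ are dense outside the unit disc. Hence we can arrange that there are numbers $\lambda_j$ with $|\lambda_j|>1$ and positive integers $e_j,e_j'$ such that:

* $\bar t_j$ has multiplier $\lambda_j^{e_j}$ under $\rho_0$;
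* if $g_j\in D_i$, then $g_j$ has multiplier $\lambda_j^{e'_j}$ under $\rho_i$.

**Step 2: the ambient manifolds.** Apply Proposition 6.1 to $\Gamma_0$ with the elements $\bar t_j$, and to each $D_i$ with its chosen generators. We obtain manifolds $Y_0,Y_1,\dots,Y_\ell$, and domains $\Omega_i=\Omega_{D_i}\subset Y_i$ for $i\ge1$.

For each $j$, write $\lambda_j=e^{\alpha_j}$ and form the Calabi–Eckmann manifold
$$C_j=\big((\mathbb C^a\setminus0)\times(\mathbb C^a\setminus0)\big)/\mathbb C,\qquad s\cdot(y,y')=(e^{\alpha_js}y,\ e^{2\pi is}y').$$
It is diffeomorphic to $S^{2a-1}\times S^{2a-1}$. Its open subset $\{y'_1\ne0\}$ is $Z_j\times\mathbb C^{a-1}$, where $Z_j=(\mathbb C^a\setminus0)/\lambda_j^{\mathbb Z}$. Choose a point $o_j\in C_j$ with $y'_1=0$.

The number $n_0=\sum_{i=0}^\ell\dim Y_i+\nu(2a-1)$ depends only on $k$.

**Step 3: the quotient.** Given $K$, choose $Q\to K$ by Lemma 5.2. Take $\Lambda$, $\Gamma$ and the $t_{q,j}$ from Proposition 5.1. Put
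$$\Omega=\Omega_\Gamma\times\Omega_1\times\dots\times\Omega_\ell,\qquad M_1=(\Omega/\Lambda)\times C_1\times\dots\times C_\nu .$$
Since $\Lambda$ has finite index in $\Gamma\times D_1\times\dots\times D_\ell$, this is a compact complex manifold of dimension $n_0$. The spaces $\Omega$ and $C_j$ are $k$-connected. So the classifying map $M_1\to B\Lambda$ is $k$-connected.

**Step 4: the Hopf tubes.** Choose distinct points $p_q\in\mathbb C^{a-1}$ for $q\in Q^0$. Fix $(q,j)$ and write $t_{q,j}=\pi t_j\pi^{-1}$ with $\pi\in\Pi$. For $y\in\mathbb C^a\setminus0$, let $y^e\ne0$ denote its coordinatewise $e$-th power.

Define a holomorphic map to $Y_0\times\dots\times Y_\ell$ factor by factor, using the maps $\psi,\iota$ of Proposition 6.1(2) for the relevant element:

* in $Y_0$, take $\psi(\iota(y^{e_j})+x_0)$;
* in $Y_i$ with $g_j\in D_i$, take $\psi(\iota(y^{e'_j})+x_i)$;
* in every other $Y_i$, take a chart with coordinate $x_i$ centred at a point of $\Omega_i$.

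Compose with $\pi$ and call the result $\Psi(y,x)$. By Proposition 6.1(2) and Step 1, there is an invertible diagonal matrix $B$ with
$$\Psi(\lambda_jy,Bx)=t_{q,j}\,\Psi(y,x).$$
The set $\Omega_{\Gamma_0}\times\Omega_1\times\dots\times\Omega_\ell$ is $\Pi$-invariant and is contained in $\Omega$. So $\Psi^{-1}(\Omega)$ is a $(\lambda_j,B)$-invariant open neighbourhood of $\{x=0\}$.

Now add the remaining factors of $M_1$. In $C_j$, take $([y],p_q+x')\in Z_j\times\mathbb C^{a-1}$. In $C_{j'}$ for $j'\ne j$, take a chart centred at $o_{j'}$. Extend $B$ by the identity on these new coordinates.

The resulting map descends to a map from a neighbourhood of the zero section of a bundle $\mathcal N$ into $M_1$. Its Jacobian is block triangular with invertible diagonal blocks, so it is a local biholomorphism. The $C_j$-coordinate shows that it is injective on the compact zero section. Hence it is an embedding on a smaller neighbourhood.

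This is a Hopf tube representing $t_{q,j}$, with $b\ge a-1=k+1$. Cores with the same $j$ are disjoint because the $p_q$ are distinct. Cores with different $j$ are disjoint because $o_j\notin Z_j\times\mathbb C^{a-1}$.

**Step 5: conclusion.** Proposition 7.1, Proposition 5.1 and Lemma 5.2 give a compact connected complex manifold $M$ of dimension $n_0$ and $k$-connected maps
$$M\longrightarrow B\Lambda\cup\bigcup_{q,j}e^2\longrightarrow Q\longrightarrow K .$$
Multiplying $M$ by a Calabi–Eckmann manifold $S^{2a-1}\times S^{2a'-1}$ with $a'\ge a$ preserves this conclusion. It realizes every dimension $n\ge n(k):=n_0+2a-1$. ∎
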